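\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Qp}{\mathbb{Q}_{+}^{\times}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title{Mahler equations with mixed bases}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a Laurent series satisfying two non-trivial equations
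$\sum a_{m}(x)f(x^{m})=0$ and $\sum b_{n}(x)f(x^{n})=0$ over $\CC(x)$. If the
$m$ are powers of one integer, and the $n$ are powers of a multiplicatively
independent integer, then $f$ is rational. This is the theorem of Adamczewski
and Bell \cite{Ad-Be}, formerly the conjecture of Loxton and van der Poorten.

We remove the assumption that each equation has a single base. The series $f$ is
rational as soon as no edge of the Newton polytope of one equation is parallel
to an edge of that of the other. Moreover, a series that satisfies equations
with bases in two subgroups of $\Qp$ satisfies a (possibly inhomogeneous) one
with bases in their intersection. The difference modules attached to such
equations need not be finite dimensional. Both results come from a structure
theorem, according to which every module of codimension at least $2$ over the
ring of Mahler operators has constant coefficients. We end with a version of
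Cobham's theorem for divide-and-conquer recurrences with several ratios.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

\subsubsection{Equations with one base}

Let $p\ge2$ be an integer. A \emph{$p$-Mahler equation} is a non-trivial linear
relation over $\CC(x)$ between $f(x),f(x^{p}),f(x^{p^{2}}),\dots$. Generating
series of $p$-automatic, and more generally of $p$-regular, sequences satisfy
such equations \cite{Bec}. Cobham \cite{Co} proved that a sequence which is
automatic in two multiplicatively independent bases $p$ and $q$ is eventually
periodic. Loxton and van der Poorten \cite{vdPo} predicted that, likewise, a
common solution $f\in\CC((x))$ of a $p$-Mahler and a $q$-Mahler equation is
rational.

This was established by Adamczewski and Bell \cite{Ad-Be}. Sch\"afke and Singer
\cite{Sch-Si} then obtained it from a statement about systems: a finite
dimensional module for the two operators $x\mapsto x^{p}$ and $x\mapsto x^{q}$
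has a basis in which both act by constant matrices. An exposition is given in
\cite{dS-Gu}. The theorem has since been carried over to elliptic curves
\cite{dS} and to Hahn series with rational bases \cite{Me}. It has also been
strengthened to algebraic independence \cite{ADHW,Ad-Fa1}, and recently to the
linear disjointness of the algebras of Mahler functions in all the different
bases \cite{Ad-Fa2}. These results all start from equations that have one base
each.

\subsubsection{Equations with several bases}

Many natural equations are not of this kind. The sequence
\begin{equation}
u(0)=1,\qquad u(n)=u(\lfloor n/2\rfloor)+u(\lfloor n/3\rfloor)+u(\lfloor n/6\rfloor),
\label{eq:EHOPR}
\end{equation}
studied in \cite{EHOPR}, leads to a relation between $f(x)$, $f(x^{2})$,
$f(x^{3})$ and $f(x^{6})$. Similar relations come from divide-and-conquer
recurrences with unequal parts \cite{Ak-Ba}, and from the recursively defined
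sets of Klarner and Rado \cite{Kl-Ra} when their pieces do not overlap. One is
led to ask whether the theorem of Adamczewski and Bell holds for them. The
simplest instance is the following. If
\begin{equation}
\begin{cases}
a_{1}(x)f(x)+a_{2}(x)f(x^{2})+a_{3}(x)f(x^{3})=0,\\
b_{1}(x)f(x)+b_{5}(x)f(x^{5})+b_{7}(x)f(x^{7})=0,
\end{cases}\label{eq:2357}
\end{equation}
with non-zero coefficients in $\CC(x)$, must $f$ be rational? As far as we know,
even this case has been open.

The difficulty is that the first step in the study of the one-base case fails.
There, the series $f(x^{p^{i}q^{j}})$ span a finite dimensional space over the
field of coefficients. From (\ref{eq:2357}) one only learns that the
$f(x^{2^{i}3^{j}5^{k}7^{l}})$ with $0\le i,j,k,l\le n$ span a space of dimension
$O(n^{2})$. There is no system of matrices to which the theorem of Sch\"afke and
Singer, or difference Galois theory, could be applied.

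\subsection{Overdetermined modules and the main results}

\subsubsection{The setting}

Let
\[
K=\bigcup_{s\ge1}\CC(x^{1/s})\ \subset\ \mathcal{P}=\bigcup_{s\ge1}\CC((x^{1/s})).
\]
Note that $K\cap\CC((x))=\CC(x)$. The group $\Qp$ of positive rationals acts on
both fields by $\sigma_{\gamma}f(x)=f(x^{\gamma})$. For a subgroup $H\subset\Qp$
let $K[H]$ be the ring of \emph{Mahler operators}
\[
P=\sum_{\gamma\in H}a_{\gamma}\sigma_{\gamma}\qquad(a_{\gamma}\in K,\text{ almost all }0),
\]
with $\sigma_{\gamma}a=\sigma_{\gamma}(a)\sigma_{\gamma}$. The operators with
constant coefficients form the commutative subring $\CC[H]$. The \emph{Newton
polytope} $\mathcal{N}(P)$ is the convex hull of the support
$\{\gamma\,|\,a_{\gamma}\ne0\}$ in $\Qp\otimes\RR$. Here a rational number is
identified with the vector of its prime exponents.

\begin{defn}
A series $f\in\mathcal{P}$ is \emph{$H$-Mahler} if $Pf\in K$ for some non-zero
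$P\in K[H]$.
\end{defn}

For $H=\langle p\rangle$ this is the usual notion. For $H=\{1\}$ it means that
$f\in K$.

\subsubsection{Two theorems on series}

\begin{thm}[Rationality Theorem]\label{thm:rational}
Let $P$ and $Q$ be non-zero Mahler operators. Assume that no edge of
$\mathcal{N}(P)$ is parallel to an edge of $\mathcal{N}(Q)$. If
$f\in\mathcal{P}$ satisfies $Pf\in K$ and $Qf\in K$, then $f\in K$.
\end{thm}

The hypothesis holds whenever the two supports generate groups with trivial
intersection. Thus the answer to the question above is positive, and the theorem
of Adamczewski and Bell is a case in which both polytopes are segments. The two
groups may even coincide, as they do for the supports $\{1,2,3\}$ and
$\{1,6,72\}$.

\begin{thm}[Intersection Theorem]\label{thm:intersection}
Let $H_{1}$ and $H_{2}$ be subgroups of $\Qp$. A series that is $H_{1}$-Mahler
and $H_{2}$-Mahler is $(H_{1}\cap H_{2})$-Mahler.
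\end{thm}

For instance, a series that satisfies one equation in the bases $2,3$ and
another in the bases $2,5$ satisfies an ordinary $2$-Mahler equation. In
general, every solution of a Mahler equation has a smallest group of bases,
well defined up to commensurability (Corollary \ref{cor:bases}).

\subsubsection{The Main Theorem}

Let $\Gamma\subset\Qp$ be a finitely generated group of rank $r\ge2$. A left
$K[\Gamma]$-module is a $K$-vector space, of any dimension, with a semilinear
action of $\Gamma$.

\begin{defn}
A $K[\Gamma]$-module $M$ is \emph{overdetermined} if, for every subgroup
$\Delta\subset\Gamma$ of rank $r-1$, every element of $M$ is killed by a
non-zero operator from $K[\Delta]$.
\end{defn}

Over the commutative ring $\CC[\Gamma]$ the same condition would say that the
support of the module has codimension at least $2$.

\begin{thm}[Structure Theorem]\label{thm:main}
Let $M$ be an overdetermined $K[\Gamma]$-module, and let $W\subset M$ be the set
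of elements killed by a non-zero operator from $\CC[\Gamma]$. Then the natural
map $K\otimes_{\CC}W\to M$ is an isomorphism.
\end{thm}

When $r=2$, a finitely generated module is overdetermined if and only if it is
finite dimensional over $K$. For $\Gamma=\langle p,q\rangle$ we therefore
recover the theorem of Sch\"afke and Singer.

\subsection{Contents of the paper}

\subsubsection{From equations to modules}

Section \ref{sec:dim} produces overdetermined modules from the hypotheses of
Theorems \ref{thm:rational} and \ref{thm:intersection}. We use the notion of
dimension for modules over crossed products found in \cite{Mc-Pe,Br-Gr}, a
reduction by Euclidean length that goes back to Bieri and Strebel \cite{Bi-St},
and a linear form of Willis's idea of minimizing the displacement of a lattice
under one of several commuting automorphisms \cite{Wi}. Section \ref{sec:const}
deals with kernels and extensions of modules with constant coefficients.

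\subsubsection{The finite dimensional case}

Even if we begin with integral bases, our argument passes through subgroups such
as $\langle2/3,5/7\rangle$, to which \cite{Sch-Si} does not apply. Section
\ref{sec:findim} therefore proves the finite dimensional case of Theorem
\ref{thm:main} for every $\Gamma$. As in \cite{dS}, the module is shown to carry
a vector bundle that is invariant under pull-back. We find this bundle by a
contraction argument, and no analytic continuation is needed.

\subsubsection{Twisted solutions}

The heart of the paper is Section \ref{sec:twist}. Following \cite{Sch-Si} we
work at the fixed point $x=1$, in the coordinate $z=\log x$. We solve the
equations formally after twisting them by a character $\chi$ of $\Gamma$, and we
let $\chi$ move in a variety whose dimension is that of the module. The Taylor
coefficients of the solution are then rational functions on this variety. The
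codimension $2$ hypothesis prevents their poles from growing, so they span a
finite dimensional space. This brings us back to the finite dimensional case.
Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main} by
induction on the dimension, and Section \ref{sec:series} contains the
applications.

\section{Torsion and dimension}\label{sec:dim}

\subsection{Generalities}

Throughout, $\Gamma\subset\Qp$ is finitely generated of rank $r\ge2$. Let $H$ be
a subgroup. The ring $K[H]$ is an iterated skew Laurent polynomial ring, hence a
noetherian domain, and it has a skew field of fractions $K(H)$. For a
$K[\Gamma]$-module $M$ put
\[
M_{H}=K(H)\otimes_{K[H]}M,\qquad\rk_{H}M=\dim_{K(H)}M_{H}.
\]
The functor $M\mapsto M_{H}$ is exact. The kernel $t_{H}(M)$ of $M\to M_{H}$
consists of the elements killed by a non-zero operator from $K[H]$. We call such
elements \emph{$H$-torsion}, and we call $M$ $H$-torsion if $M_{H}=0$.

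The group $\Gamma$ acts on $K(H)$ by conjugation and semilinearly on $M_{H}$. In
particular $t_{H}(M)$ is a $K[\Gamma]$-submodule. If $H'\subset H$ has finite
index then $t_{H'}(M)=t_{H}(M)$, because for $0\ne P\in K[H]$ the modules $K[H]$
and $K[H]P$ are free of the same finite rank over $K[H']$.

Let $\dim M$ be the largest rank of a subgroup $H$ with $M_{H}\ne0$, and put
$\dim0=-1$. Then $\dim M=\max(\dim N,\dim M/N)$ for every submodule $N$, and $M$
is overdetermined if and only if $\dim M\le r-2$.

\begin{lem}\label{lem:finite rank}
Let $\Gamma=H\times\langle g_{1},\dots,g_{c}\rangle$, where the $g_{i}$ are
multiplicatively independent. If $M$ is finitely generated and is
$\langle H,g_{i}\rangle$-torsion for every $i$, then $\rk_{H}M<\infty$.
\end{lem}

\begin{proof}
Let $m\in M$. A relation over $K[\langle H,g_{i}\rangle]$ shows that, for some
$N$, all the $\sigma_{g_{i}}^{n}m$ ($n\in\ZZ$) lie in the $K(H)$-span of those
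with $0\le n<N$. Take the same $N$ for all $i$. Since $\Gamma$ is commutative,
the $K(H)$-span of the orbit of $m$ has dimension at most $N^{c}$.
\end{proof}

Fix a basis of $\Gamma$. A \emph{coordinate subgroup} is one generated by part
of the basis. In the next two proofs we identify $\Gamma$ with $\ZZ^{r}$ and use
the following observation. If the $\sigma_{a}m$ with $|a|\le n$ span a space of
dimension $O(n^{d-1})$ over $K$, then $\dim K[\Gamma]m<d$. Indeed, a subgroup of
rank $d$ has $\gg n^{d}$ points in this ball, so $m$ is torsion for it.

\begin{lem}\label{lem:coordinates}
If $M$ is $H$-torsion for every coordinate subgroup $H$ of rank $d$, then
$\dim M<d$.
\end{lem}

\begin{proof}
The case $d=0$ is trivial. Let $d\ge1$ and $m\in M$. For each set $I$ of $d$
indices choose a non-zero operator that kills $m$ and is supported in $\NN^{I}$.
Let $e_{I}$ be its leading exponent in the degree-lexicographic order, and let
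$C$ bound the coordinates of all the $e_{I}$. If $d$ of the coordinates of
$a\in\NN^{r}$ are $\ge C$, then $a\in e_{I}+\NN^{r}$ for some $I$, so
$\sigma_{a}m$ is a $K$-linear combination of $\sigma_{b}m$ with $b\in\NN^{r}$,
$b<a$. Hence the $\sigma_{a}m$ with $a\in\NN^{r}$ of degree at most $n$ span a
space of dimension $O(n^{d-1})$. By translation the same bound holds for the
ball of radius $n$.
\end{proof}

\subsection{Two sources of overdetermined modules}

\begin{lem}\label{lem:edges}
Let $m$ be killed by non-zero operators $P,Q\in K[\Gamma]$. If no edge of
$\mathcal{N}(P)$ is parallel to an edge of $\mathcal{N}(Q)$, then $K[\Gamma]m$
is overdetermined.
\end{lem}

\begin{proof}
Given $a\in\ZZ^{r}$, choose a vertex $u$ of $\mathcal{N}(P)$ at which
$\langle a,\cdot\rangle$ is maximal. The relation $\sigma_{a-u}Pm=0$ expresses
$\sigma_{a}m$ in terms of the $\sigma_{a-u+b}m$, where $b\ne u$ runs over the
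support of $P$. All the vectors $a-u+b$ are shorter than $a$, unless
\[
2\langle a,u-b\rangle\le|u-b|^{2}
\]
for some $b$. Call $a$ exceptional for $P$ in this case. Once and for all, write
each $u-b$ as a non-negative combination of the vectors $e=u-u'$, where $u'$
runs over the vertices adjacent to $u$. All the $\langle a,e\rangle$ are
non-negative. So if $a$ is exceptional, one of them is bounded by a constant
depending only on $P$.

The same applies to $Q$. By the hypothesis, the points that are exceptional for
both operators lie within a bounded distance of finitely many subspaces of
codimension $2$. There are $O(n^{r-2})$ such points with $|a|\le n$, and by
induction on $|a|^{2}$ the corresponding $\sigma_{a}m$ span all the
$\sigma_{a}m$ with $|a|\le n$.
\end{proof}

\begin{prop}\label{prop:tidy}
Let $\Gamma=H\times\langle p,q\rangle$, with $p$ and $q$ multiplicatively
independent, and let $M$ be a $K[\Gamma]$-module with $\rk_{H}M<\infty$. Then
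$M$ has an overdetermined submodule $M'$ such that $M/M'$ is $H$-torsion.
\end{prop}

\begin{proof}
Use the basis of $\Gamma$ formed by $p$, $q$ and a basis of $H$. Let $M'$ be the
intersection of the $t_{\Delta}(M)$ over the coordinate subgroups $\Delta$ of
rank $r-1$. It is overdetermined by Lemma \ref{lem:coordinates}. Since $M/M'$
embeds in $\bigoplus_{\Delta}M/t_{\Delta}(M)$, it suffices to show that each
summand is $H$-torsion. So we fix $\Delta$, assume that $t_{\Delta}(M)=0$ and
$M_{H}\ne0$, and look for a contradiction.

If $\Delta\supset H$, then a non-zero element of $M$ generates a free
$K[\Delta]$-module, which has infinite rank over $K[H]$. This is impossible.
Hence $\Delta=H_{0}\times\langle p,q\rangle$ and $H=H_{0}\times\langle t\rangle$.
Put $F=K(H_{0})$, $T=\sigma_{t}$, $\sigma=\sigma_{p}$ and $\tau=\sigma_{q}$. The
skew Laurent polynomial ring $R=F[T,T^{-1}]$ is a principal ideal domain with
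skew field of fractions $K(H)$, and $N=M_{H_{0}}$ is an $R$-module with
$K(H)\otimes_{R}N=M_{H}$. Since $N$ embeds in $M_{\Delta}$, for every non-zero
$v\in N$ the elements $\sigma^{i}\tau^{j}v$ are linearly independent over $F$.

By a lattice we mean here a finitely generated $R$-submodule of $N$ that spans
$M_{H}$. Sums, intersections and $\Gamma$-translates of lattices are lattices.
If $L\subset L'$ are lattices then $\dim_{F}L'/L<\infty$. We may therefore fix a
function $\mu$ on lattices with $\mu(L')-\mu(L)=\dim_{F}L'/L$ for $L\subset L'$.
It satisfies $\mu(L+L')+\mu(L\cap L')=\mu(L)+\mu(L')$ for all $L,L'$. Put
\[
L^{+}=L+\sigma L,\qquad\delta(L)=\mu(L^{+})-\mu(L)\in\NN.
\]
As $(L+L')^{+}=L^{+}+L'^{+}$ and $(L\cap L')^{+}\subset L^{+}\cap L'^{+}$, we
have
\[
\delta(L+L')+\delta(L\cap L')\le\delta(L)+\delta(L').
\]
Hence the lattices that minimize $\delta$ are closed under finite sums. They are
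also permuted by $\tau$. Let $L$ be one of them, and put
\[
L'_{n}=\sum_{0\le j<n}\tau^{j}L,\qquad L_{n}=\sum_{0\le i<n}\sigma^{i}L'_{n}.
\]
Then $\delta(L'_{n})=\delta(L)$, and therefore
\begin{equation}
\dim_{F}L_{n}/L\le n\dim_{F}(L+\tau L)/L+n\delta(L)=O(n).\label{eq:linear growth}
\end{equation}

Take $0\ne v\in L$, and let $V_{n}\subset L_{n}$ be the $F$-span of the
$\sigma^{i}\tau^{j}v$ with $0\le i,j<n$. The image of $L$ in $M_{H}$ is a free
$R$-module, and we use a basis of it as a basis of $M_{H}$. The valuations of
$K(H)=F(T)$ at $T=0$ and at $T=\infty$ are invariant under $\sigma$ and $\tau$.
So on the coordinates of the elements of $V_{n}$ both valuations are $\ge-Cn$,
for a constant $C$. For elements of $V_{n}\cap L$ these coordinates are Laurent
polynomials, with exponents in $[-Cn,Cn]$. The kernel of $L\to M_{H}$ is finite
dimensional over $F$, so $\dim_{F}(V_{n}\cap L)=O(n)$. Together with
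(\ref{eq:linear growth}) this gives $n^{2}=\dim_{F}V_{n}=O(n)$, a contradiction.
\end{proof}

\section{Constant modules}\label{sec:const}

Call a $K[\Gamma]$-module \emph{constant} if it is isomorphic to $K\otimes W$,
with the diagonal action of $\Gamma$, for a torsion $\CC[\Gamma]$-module $W$.
Unadorned tensor products are over $\CC$. Note that $K\otimes W$ is $H$-torsion
if and only if $W$ is a torsion $\CC[H]$-module.

\begin{lem}\label{lem:free}
We have $K=\CC\oplus K^{0}$, where $K^{0}$ has a basis over $\CC$ that is
permuted freely by $\Qp$.
\end{lem}

\begin{proof}
By partial fractions, $K=\bigoplus_{\alpha\in\QQ}\CC x^{\alpha}\oplus K'$, where
$K'$ consists of the functions that vanish at $0$ and are finite at $\infty$.
The monomials with $\alpha\ne0$ are permuted freely. Let $\Omega$ be the
quotient of $\CC^{\times}$ by the roots of unity, a uniquely divisible group.
Then $K'=\bigoplus_{\omega\in\Omega}K'_{\omega}$, where $K'_{\omega}$ consists
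of the functions at whose poles $x$ takes values in the class $\omega$. We have
$\sigma_{\gamma}K'_{\omega}=K'_{\omega^{1/\gamma}}$, so the summands with
$\omega\ne1$ are permuted freely.

The space $K'_{1}$ is spanned by the series $\sum_{n\ge1}n^{j}\phi(n)x^{n/s}$
with $\phi$ periodic. We claim that the series
\[
\sigma_{\gamma}\Big(\sum_{n\ge1}n^{j}\eta(n)x^{n}\Big),
\]
where $\gamma\in\Qp$, $j\ge0$ and $\eta$ is a primitive Dirichlet character,
form a basis of it. After clearing denominators, this amounts to a known fact
(see \cite{CDZ}): the functions $n\mapsto\eta(n/d)$, taken to be $0$ when
$d\nmid n$, with $d\cdot\mathrm{cond}(\eta)\mid N$, form a basis of the
$N$-periodic functions. To see it, let $X_{d}$ be the set of $n$ with
$\gcd(n,N)=d$. The functions attached to a given $d$ restrict to a basis of the
$N$-periodic functions on $X_{d}$, and they vanish on $X_{d'}$ unless $d\mid d'$.
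\end{proof}

It follows that for any $\CC[\Gamma]$-module $W$,
\begin{equation}
K\otimes W=W\oplus(K^{0}\otimes W),\quad\text{with }K^{0}\otimes W\text{ free over }\CC[\Gamma].
\label{eq:free}
\end{equation}
In particular, in a constant module $K\otimes W$ the subspace $W$ is intrinsic.
It is the set of torsion elements over $\CC[\Gamma]$.

\begin{lem}\label{lem:constant}
(i) The kernel of a homomorphism between constant modules is constant.

(ii) Let $0\to M_{1}\to M\to M_{2}\to0$ be exact, with $M_{1}$ and $M_{2}$
constant. If $M_{2}$ is finitely generated and overdetermined, then $M$ is
constant.
\end{lem}

\begin{proof}
(i) By (\ref{eq:free}), a homomorphism $K\otimes W_{1}\to K\otimes W_{2}$ maps
$W_{1}$ to $W_{2}$. It is therefore of the form $1\otimes\varphi$, and its
kernel is $K\otimes\ker\varphi$.

(ii) Write $M_{i}=K\otimes W_{i}$. The module $W_{2}$ is finitely generated. For
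each coordinate subgroup $\Delta$ of rank $r-1$ it is killed by a non-zero
element of $\CC[\Delta]$, and these $r$ Laurent polynomials have no common
factor. So the support of $W_{2}$ has codimension at least $2$, and
$\mathrm{Ext}^{1}_{\CC[\Gamma]}(W_{2},-)$ vanishes on free modules.

Let $U\subset M$ be the preimage of $W_{2}$. Then $U/W_{1}$ is an extension of
$W_{2}$ by the free module $K^{0}\otimes W_{1}$, so it splits. The preimage in
$U$ of a complement is an extension $W$ of $W_{2}$ by $W_{1}$. By the five
lemma, $K\otimes W\to M$ is an isomorphism.
\end{proof}

\section{Finite dimensional modules and vector bundles}\label{sec:findim}

\begin{thm}\label{thm:findim}
Every $K[\Gamma]$-module of finite dimension over $K$ is constant.
\end{thm}

If $\Gamma$ is generated by two integers this is due to Sch\"afke and Singer
\cite{Sch-Si}. The proof occupies the next three subsections.

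\subsection{A contraction argument}

Write $M=K^{n}$, with $\sigma_{\gamma}$ acting by
$m(x)\mapsto A_{\gamma}(x)m(x^{\gamma})$. Put $K_{s}=\CC(x^{1/s})$. The group
$\mathcal{G}=\mathrm{Gal}(K/K_{1})\simeq\prod_{\ell}\ZZ_{\ell}$ acts on $M$
coordinatewise. Let $S$ be the finite set of primes that occur in elements of
$\Gamma$. Since $r\ge2$, for each $\ell\in S$ we can choose $g_{\ell}\in\Gamma$
with
\[
g_{\ell}<1,\qquad\ord_{\ell}(g_{\ell})=0.
\]
Replacing $x$ by $x^{s}$ in all the matrices does not affect the assertion, so
we may assume that every $A_{g_{\ell}}$ has entries in $K_{1}$. Then
$A_{g_{\ell}^{k}}$, for $k\ge0$, has entries in $K_{s}$ with $s$ a power of the
denominator of $g_{\ell}$. Thus
\begin{equation}
A_{g_{\ell}^{k}}\text{ is fixed by }\ZZ_{\ell}\times\prod_{\ell'\notin S}\ZZ_{\ell'}.
\label{eq:fixed}
\end{equation}

\begin{lem}\label{lem:contraction}
Let $\Gamma$ and $\mathcal{G}$ act on a metric space. Assume that
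$\sigma_{\gamma}$ multiplies distances by $\gamma$ and that $\mathcal{G}$ acts
by isometries. Let $a$ be a point such that, for every $\gamma$, the point
$\sigma_{\gamma}a$ is fixed by all the elements of $\mathcal{G}$ that fix
$A_{\gamma}$. Let $g$ be one of the $g_{\ell}$, and $a_{k}=\sigma_{g}^{k}a$.
Then $(a_{k})$ is a Cauchy sequence, and as $k\to\infty$,
\[
\dist(\sigma_{\gamma}a_{k},a_{k})\to0\quad(\gamma\in\Gamma),\qquad
\sup_{\zeta\in\mathcal{G}}\dist(\zeta a_{k},a_{k})\to0.
\]
\end{lem}

\begin{proof}
We have $\dist(\sigma_{\gamma}a_{k},a_{k})=g^{k}\dist(\sigma_{\gamma}a,a)$. This
gives the first limit and, for $\gamma=g$, the Cauchy property. For the same
reason the sequence $\sigma_{h}^{k}a$ is bounded when $h=g_{\ell}$. Passing
through the point $\sigma_{g}^{k}\sigma_{h}^{k}a$ we get
\[
\dist(\sigma_{g}^{k}a,\sigma_{h}^{k}a)\le
g^{k}\dist(a,\sigma_{h}^{k}a)+h^{k}\dist(\sigma_{g}^{k}a,a)\to0.
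\]
By (\ref{eq:fixed}), an element of $\ZZ_{\ell}$ with $\ell\in S$ moves $a_{k}$
by at most twice this distance, and $\prod_{\ell'\notin S}\ZZ_{\ell'}$ fixes
$a_{k}$. Since $S$ is finite, the second limit follows.
\end{proof}

\subsection{An invariant lattice}

Let $\mathcal{O}=\bigoplus_{\alpha\in\QQ}\CC x^{\alpha}$. In this section a
\emph{lattice of level $s$} is a submodule $\Lambda=A\mathcal{O}^{n}$ with
$A\in GL_{n}(K_{s})$. For two such lattices put
\[
\dist(A\mathcal{O}^{n},A'\mathcal{O}^{n})=\frac{1}{s}\,
\#\{b\in\CC^{\times}\,|\,A^{-1}A'\text{ or its inverse has a pole at }x^{1/s}=b\}.
\]
This does not depend on the choice of $s$, $A$ and $A'$, and it is a metric on
the set of all lattices. The group $\mathcal{G}$ acts by isometries. Applying
$\sigma_{\gamma}$ to both lattices replaces $(A^{-1}A')(x)$ by
$(A^{-1}A')(x^{\gamma})$, and so multiplies the distance by $\gamma$. Lemma
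\ref{lem:contraction} applies with $a=\mathcal{O}^{n}$. It gives lattices
$\Lambda_{k}$ with
$\varepsilon_{k}=\sup_{\zeta}\dist(\zeta\Lambda_{k},\Lambda_{k})\to0$.

We claim that there is a lattice $\Lambda'_{k}$ of level $1$ with
$\dist(\Lambda'_{k},\Lambda_{k})\le\varepsilon_{k}$. Write
$\Lambda_{k}=A\mathcal{O}^{n}$ with $A\in GL_{n}(K_{s})$. For
$c\in\CC^{\times}$, each $s$-th root $b$ of $c$ defines an embedding of $K_{s}$
in $\CC((x-c))$ over $K_{1}$. Let $L_{b}\subset\CC((x-c))^{n}$ be the
$\CC[[x-c]]$-span of the columns of $A$ under this embedding. Averaging
$\dist(\zeta\Lambda_{k},\Lambda_{k})$ over $\mathrm{Gal}(K_{s}/K_{1})$ gives
\[
\sum_{c}\frac{1}{s^{2}}\,\#\{(b,b')\,|\,b^{s}=b'^{s}=c,\ L_{b}\ne L_{b'}\}\le\varepsilon_{k}.
\]
For each $c$ choose a root $b(c)$ for which the number of $b'$ with
$L_{b'}\ne L_{b(c)}$ is least. For almost all $c$ we have
$L_{b(c)}=\CC[[x-c]]^{n}$. As $\CC[x,x^{-1}]$ is a principal ideal domain, there
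is a matrix $A'\in GL_{n}(K_{1})$ whose columns span $L_{b(c)}$ for every $c$.
The lattice $\Lambda'_{k}=A'\mathcal{O}^{n}$ is as claimed.

Now $\dist(\sigma_{\gamma}\Lambda'_{k},\Lambda'_{k})\to0$ for each $\gamma$. But
both lattices have a level $s$ that depends only on $\gamma$, so this distance
lies in $s^{-1}\ZZ$, and it vanishes for large $k$. Since $\Gamma$ is finitely
generated, we obtain a lattice $\Lambda$ with $\sigma_{\gamma}\Lambda=\Lambda$
for all $\gamma\in\Gamma$.

\subsection{The points $0$ and $\infty$}

Let $v$ be one of the valuations $v_{0},v_{\infty}$ of $K$, where $v_{0}(x)=1$
and $v_{\infty}(x)=-1$. By a \emph{norm} we mean a function
$\omega:M\to\RR\cup\{\infty\}$ with
\[
\omega(am)=v(a)+\omega(m),\qquad\omega(m+m')\ge\min(\omega(m),\omega(m')),
\]
whose difference from $\omega^{\mathrm{st}}(m)=\min_{i}v(m_{i})$ is bounded on
$M\setminus\{0\}$. The norms form a complete metric space for the supremum of
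the difference, and $\mathcal{G}$ acts on it by isometries. The action
\[
(\sigma_{\gamma}\omega)(m)=\gamma\cdot\omega(\sigma_{\gamma}^{-1}m)
\]
multiplies distances by $\gamma$, and
$(\sigma_{\gamma}\omega^{\mathrm{st}})(m)=\omega^{\mathrm{st}}(A_{\gamma}^{-1}m)$.
By Lemma \ref{lem:contraction} there is a norm $\omega$ that is fixed by both
$\Gamma$ and $\mathcal{G}$.

Let $m=\sum_{i=0}^{s-1}x^{i/s}m^{(i)}$ with $m^{(i)}\in K_{1}^{n}$. Each term is
a $\CC$-linear combination of the $\mathcal{G}$-conjugates of $m$, so
\begin{equation}
\omega(m)=\min_{i}\omega(x^{i/s}m^{(i)}).\label{eq:isotypic}
\end{equation}
The valuation $v$ is discrete on $K_{1}$, and the balls of $\omega$ in
$K_{1}^{n}$ form a chain of finitely generated modules over the valuation ring.
A basis $e_{1},\dots,e_{n}$ adapted to this chain is \emph{orthogonal}, that is,
\[
\omega\Big(\sum a_{i}e_{i}\Big)=\min_{i}\,(v(a_{i})+\omega(e_{i}))
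\]
for $a_{i}\in K_{1}$. By (\ref{eq:isotypic}) this remains true for $a_{i}\in K$.
Thus the finite values of $\omega$ form a finite union of cosets of $\QQ$ in
$\RR$. This set is stable under multiplication by $\Gamma$, so it equals $\QQ$.
Multiplying the $e_{i}$ by powers of $x$, we can make $\omega(e_{i})=0$.

Let $\omega_{0}$ and $\omega_{\infty}$ be the norms obtained for $v_{0}$ and
$v_{\infty}$. Their bases and a basis of $\Lambda$ are defined over some
$K_{s}$. Together they define a vector bundle on the projective line with
coordinate $x^{1/s}$. By the Birkhoff--Grothendieck theorem this bundle is a sum
of line bundles. In other words, $\Lambda$ has an $\mathcal{O}$-basis
$e_{1},\dots,e_{n}$ that is orthogonal for both norms, with $\omega_{0}(e_{i})=0$
and $\omega_{\infty}(e_{i})=d_{i}\in s^{-1}\ZZ$.

For $0\ne a\in\mathcal{O}$ we have $v_{0}(a)+v_{\infty}(a)\le0$. Hence for
$c\in\RR$ the $K$-span of
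\[
\{m\in\Lambda\,|\,\omega_{0}(m)+\omega_{\infty}(m)\ge c\}
\]
has dimension $\#\{i\,|\,d_{i}\ge c\}$. The operator $\sigma_{\gamma}$ maps this
set onto the one defined by $\gamma c$. So the finite set of the $d_{i}$ is
stable under multiplication by $\Gamma$, and all the $d_{i}$ vanish. Therefore
\[
W=\{m\in\Lambda\,|\,\omega_{0}(m)\ge0,\ \omega_{\infty}(m)\ge0\}=\bigoplus\CC e_{i}
\]
is stable under $\Gamma$, and $M=K\otimes W$. This proves Theorem
\ref{thm:findim}.

\subsection{A consequence at $x=1$}

From now on we embed $K$ in $\CC((z))$ by $x^{\alpha}\mapsto e^{\alpha z}$. The
action of $\Qp$ extends by $\sigma_{\gamma}u(z)=u(\gamma z)$. Since $z$ is
transcendental over $K$, the submodule
\[
\mathcal{U}=K[z,z^{-1}]\subset\CC((z))
\]
is the direct sum of the $Kz^{j}$.

\begin{cor}\label{cor:at 1}
Let $\Delta\subset\Qp$ be finitely generated of rank at least $2$. An element of
$\CC((z))/\mathcal{U}$ that is $\langle g\rangle$-torsion for every
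$1\ne g\in\Delta$ is zero.
\end{cor}

\begin{proof}
Let $u\in\CC((z))$ represent it. As $\mathcal{U}$ is $\langle g\rangle$-torsion,
so is $u$. By Lemma \ref{lem:finite rank} and Theorem \ref{thm:findim},
$K[\Delta]u=K\otimes W$ for a finite dimensional $\Delta$-stable subspace
$W\subset\CC((z))$. For $1\ne g\in\Delta$, some non-zero polynomial in
$\sigma_{g}$ kills $W$. It has only finitely many roots of the form $g^{j}$, so
$W$ consists of Laurent polynomials in $z$.
\end{proof}

\section{Twisted formal solutions}\label{sec:twist}

For a field $k\supset\CC$ and a character $\chi:\Gamma\to k^{\times}$, let
$k((z))_{\chi}$ be the $K[\Gamma]$-module $k((z))$ with the action
\[
\sigma_{\gamma}y(z)=\chi(\gamma)y(\gamma z).
\]

In this section $M$ is a finitely generated module of dimension $d$, where
$0\le d\le r-2$, and $\Gamma=H\times H'$, where $H$ has rank $d$ and
$M_{H}\ne0$. By Lemma \ref{lem:finite rank}, $\rk_{H}M<\infty$. Let $k_{0}$ be
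the field of fractions of $\CC[H]$. We call $h\mapsto\sigma_{h}\in k_{0}^{\times}$
the \emph{tautological character} of $H$. We also fix a total order on $H$ that
is compatible with multiplication.

\subsection{Existence}

\begin{prop}\label{prop:existence}
There exist a finite extension $k$ of $k_{0}$, a character
$\chi:\Gamma\to k^{\times}$ extending the tautological one, and a non-zero
homomorphism $M\to k((z))_{\chi}$.
\end{prop}

The second step of the proof adapts to a skew field the argument that two
commuting dilations admit no non-zero slopes; see \cite[Case 2Q]{Sch-Si} and
\cite[Section 4]{dS}.

\begin{proof}
Let $\psi$ be the $\CC$-automorphism of $k_{0}$ with
$\psi(\sigma_{h})=h\sigma_{h}$. Let $D$ be the skew field of series
\[
\sum_{j\gg-\infty}z^{j}c_{j}\quad(c_{j}\in k_{0}),\qquad cz=z\psi(c).
\]
It is complete for the $z$-adic valuation $v$. It contains $K[H]$, and hence
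$K(H)$. The action of $\Gamma$ on $K(H)$ extends to $D$ by
${}^{\gamma}(\sum z^{j}c_{j})=\sum z^{j}\gamma^{j}c_{j}$.

The space $\mathrm{Hom}_{K(H)}(M_{H},D)$ is a non-zero, finite dimensional right
$D$-vector space. For $\gamma\in H'$ it carries the operator
\[
(\Phi_{\gamma}y)(m)={}^{\gamma}\big(y(\sigma_{\gamma}^{-1}m)\big).
\]
These operators commute, and $\Phi_{\gamma}(ya)=\Phi_{\gamma}(y)\,{}^{\gamma}a$
for $a\in D$. In particular they are $k_{0}$-linear and bounded. Let $Y$ be a
minimal non-zero $D$-subspace stable under all of them. Lattices in $Y$ are
taken over the valuation ring of $D$. Let $p$ and $q$ be two elements of a basis
of $H'$.

\emph{Step 1. After replacing $p$ by $p^{-1}$ if necessary, there is a lattice
$L$ with $\Phi_{p}L\subset L$.} Fix a lattice $L_{0}$, let $|\cdot|$ be the
associated norm, and put $L_{n}=\bigcap_{i=0}^{n}\Phi_{p}^{-i}L_{0}$.

Suppose first that no $L_{n}$ is contained in $L_{0}z$. For each $j$, the images
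of the $L_{n}$ in the finite dimensional $k_{0}$-space $L_{0}/L_{0}z^{j}$
stabilize. The stable images form a surjective system of non-zero spaces, so by
completeness $\bigcap L_{n}\ne0$. Thus some non-zero vector has a bounded
forward orbit under $\Phi_{p}$. Suppose next that $L_{n}\subset L_{0}z$. Then
$|y|<\max_{1\le i\le n}|\Phi_{p}^{i}y|$ for all $y\ne0$, and by induction every
backward orbit is bounded.

So, for $p$ or for $p^{-1}$, the vectors with bounded forward orbit form a
non-zero subspace. It is stable under all the $\Phi_{\gamma}$, hence equal to
$Y$. We take $L=\sum_{i\ge0}\Phi_{p}^{i}L_{0}$.

\emph{Step 2. We have $\Phi_{p}L=L$.} The leading coefficient with respect to
the order on $H$ extends from $\CC[H]$ to a homomorphism
$\lc:k_{0}^{\times}\to\CC^{\times}$, and
\begin{equation}
\lc(\psi(c))\equiv\lc(c)\bmod H.\label{eq:lc}
\end{equation}
Hence $\epsilon(z^{j}c_{j}+z^{j+1}c_{j+1}+\cdots)=\lc(c_{j})$, for $c_{j}\ne0$,
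defines a homomorphism $\epsilon:D^{\times}\to\CC^{\times}/H$. It satisfies
$\epsilon({}^{\gamma}a)=\gamma^{v(a)}\epsilon(a)$. Let $A$ and $B$ be the
matrices of $\Phi_{p}$ and $\Phi_{q}$ in a basis of $L$. Then
$A\cdot{}^{p}B=B\cdot{}^{q}A$. Taking Dieudonn\'e determinants and applying
$\epsilon$, we get
\[
p^{v(\det B)}\equiv q^{v(\det A)}\bmod H.
\]
Therefore $\dim_{k_{0}}L/\Phi_{p}L=v(\det A)=0$.

\emph{Step 3. A common eigenvector.} Let $\overline{A}$ be the reduction of $A$
modulo $z$, an invertible matrix over $k_{0}$. On $Lz^{j}/Lz^{j+1}$ the operator
$\Phi_{p}$ has the matrix $p^{j}\psi^{j}(\overline{A})$. Extend $\psi$ to an
algebraic closure of $k_{0}$, and fix an eigenvalue $\lambda$ of $\overline{A}$.

We claim that $\lambda$ is an eigenvalue of $p^{j}\psi^{j}(\overline{A})$ for
only finitely many $j$. Otherwise $\lambda=p^{j}\psi^{j}(\lambda')$ for two
values of $j$ and the same eigenvalue $\lambda'$ of $\overline{A}$. Then
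$\psi^{i}(\lambda)=p^{-i}\lambda$ for some $i\ne0$. If $\lambda$ has degree $e$
and norm $c$ over $k_{0}$, this gives $\psi^{i}(c)=p^{-ie}c$, contrary to
(\ref{eq:lc}).

Let $k=k_{0}(\lambda)$, and extend scalars from $k_{0}$ to $k$. For large $J$,
the operator $\Phi_{p}-\lambda$ is bijective on $Lz^{J}$, by completeness, and
it is injective on $Y/Lz^{-J}$. Its kernel on $Y$ is therefore isomorphic to its
kernel on $Lz^{-J}/Lz^{J}$, which is non-zero and finite dimensional. This
kernel is stable under the commuting operators $\Phi_{\gamma}$. After a further
finite extension of $k$ it contains a vector $y\ne0$ with
$\Phi_{\gamma}y=\chi(\gamma)^{-1}y$, for a character $\chi$ of $H'$.

Extend $\chi$ to $\Gamma$ by the tautological character. We view $y$ as a map
from $M_{H}$ to $D\otimes_{k_{0}}k=k((z))$. It is $K$-linear, and it is
$H'$-equivariant for the action twisted by $\chi$. It is $H$-equivariant as
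well, since left multiplication by $\sigma_{h}$ sends $\sum z^{j}c_{j}$ to
$\sum z^{j}h^{j}\chi(h)c_{j}$. As $M$ spans $M_{H}$, the resulting homomorphism
$M\to k((z))_{\chi}$ is non-zero.
\end{proof}

\subsection{A finiteness theorem}

Let $k$ and $\chi$ be as in Proposition \ref{prop:existence}.

\begin{thm}\label{thm:finiteness}
If $y=\sum c_{j}z^{j}\in k((z))_{\chi}$ generates an overdetermined module, then
the $c_{j}$ span a finite dimensional vector space over $\CC$.
\end{thm}

\begin{proof}
We may assume that $d\ge1$. Let $\mathbb{T}=\mathrm{Hom}(\Gamma,\CC^{\times})$,
and let $\iota\in\mathbb{T}$ be the inclusion of $\Gamma$ in $\CC^{\times}$. We
evaluate elements $R=\sum r_{\gamma}\sigma_{\gamma}$ of $\CC[\Gamma]$ at
characters in the usual way. If $R\ne0$ and $\theta$ is a character with values
in any field containing $\CC$, then
\begin{equation}
R(\theta\iota^{j})=\sum r_{\gamma}\theta(\gamma)\gamma^{j}\ne0\quad\text{for }j\gg0.
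\label{eq:dominant}
\end{equation}
To see this, apply a $\CC$-linear functional that does not vanish on the
coefficient of the largest $\gamma$ in the support.

For each subgroup $\Delta$ of rank $r-1$ choose a non-zero
$P_{\Delta}\in K[\Delta]$ that kills $y$. After multiplying it by a power of
$x-1$ we can write
\[
P_{\Delta}=\sum_{i\ge0}z^{i}R_{\Delta,i},\qquad R_{\Delta,i}\in\CC[\Delta],\quad R_{\Delta,0}\ne0.
\]
The coefficient of $z^{j}$ in $P_{\Delta}y=0$ gives
\begin{equation}
R_{\Delta,0}(\chi\iota^{j})\,c_{j}=-\sum_{i\ge1}R_{\Delta,i}(\chi\iota^{j-i})\,c_{j-i}.
\label{eq:recursion}
\end{equation}

Let $V$ be the spectrum of the integral closure of $\CC[\chi(\Gamma)]$ in $k$.
It is a normal variety of dimension $d$ with function field $k$, and $\chi$
defines a morphism $V\to\mathbb{T}$, $a\mapsto\chi_{a}$. Let $\overline{V}$ be a
normal projective compactification of $V$. We claim that there is a $J$ with the
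following property:
\begin{itemize}
\item[$(*)$] for every $j\ge J$ and every prime divisor $E$ of $\overline{V}$
there is a $\Delta$ such that $R_{\Delta,0}(\chi\iota^{j})$ and all the elements
of $\chi(\Delta)$ are units at $E$.
\end{itemize}

Only finitely many $E$ lie in $\overline{V}\setminus V$. For each of them, take
$\Delta$ inside the kernel of $\ord_{E}\circ\chi:\Gamma\to\ZZ$, and apply
(\ref{eq:dominant}) to the reduction of $\chi|_{\Delta}$ along $E$.

If $E$ meets $V$, all the $\chi(\gamma)$ are units at $E$. Let
$Z\subset\mathbb{T}$ be the set of common zeros of the $R_{\Delta,0}$, where
$\Delta$ runs over the coordinate subgroups of rank $r-1$. These Laurent
polynomials have no common factor, so $\dim Z\le r-2$. Consider the morphism
\[
V\times Z\to\mathbb{T},\qquad(a,\theta)\mapsto\chi_{a}^{-1}\theta.
\]
Over the complement of some hypersurface its fibers are empty or of dimension at
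most $d-2$. By (\ref{eq:dominant}), $\iota^{j}$ lies in this complement for
$j\gg0$. For such $j$ the set $\{a\in V\,|\,\chi_{a}\iota^{j}\in Z\}$ contains
no divisor of $V$. Hence, whatever $E$ is, one of the
$R_{\Delta,0}(\chi\iota^{j})$ is a unit at $E$. This proves $(*)$.

From $(*)$ and (\ref{eq:recursion}) we get, by induction on $j$,
\[
\ord_{E}(c_{j})\ge\min_{i<J}\ord_{E}(c_{i})
\]
for all $j$ and all $E$. Only finitely many $c_{i}$ with $i<J$ are non-zero. So
all the $c_{j}$ lie in the Riemann--Roch space of one Weil divisor on
$\overline{V}$, and this space is finite dimensional.
\end{proof}

\subsection{Return to rational functions}

\begin{prop}\label{prop:rational solution}
If $y\in k((z))_{\chi}$ generates a module of dimension at most $d$, then
$y\in\mathcal{U}\otimes k$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:finiteness}, $y$ lies in the submodule $\CC((z))\otimes k$.
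Suppose that its image $\overline{y}$ in $(\CC((z))/\mathcal{U})\otimes k$ is
non-zero.

Let $\nu$ be the valuation of $k_{0}$ that assigns to a non-zero element of
$\CC[H]$ the least element of its support, and extend it to $k$. Its values lie
in $H\otimes\QQ$ and its residue field is $\CC$. The kernel $\Delta$ of
$\nu\circ\chi$ has rank $r-d\ge2$ and meets $H$ trivially. Since the residue
field is $\CC$, every finite dimensional $\CC$-subspace of $k$ has a basis with
distinct valuations. After multiplying $y$ by an element of $k^{\times}$ we may
thus write
\[
\overline{y}=\overline{u}_{1}\otimes1+\sum_{i\ge2}\overline{u}_{i}\otimes\phi_{i},
\qquad\overline{u}_{1}\ne0,
\]
with all the $\phi_{i}$ in the maximal ideal of $\nu$.

Let $1\ne g\in\Delta$. The group $\langle H,g\rangle$ has rank $d+1$, so $y$ is
killed by a non-zero operator $P=\sum_{h\in H}\sigma_{h}P_{h}$ with
$P_{h}\in K[\langle g\rangle]$. We may assume that the least $h$ with
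$P_{h}\ne0$ is $h=1$. Write $P_{1}=\sum a_{n}\sigma_{g}^{n}$. In the expansion
of $P\overline{y}$, all the second factors $\chi(h)\chi(g)^{n}$ and
$\chi(h)\chi(g)^{n}\phi_{i}$ lie in the valuation ring. Reducing them modulo the
maximal ideal gives
\[
\sum a_{n}\kappa^{n}\sigma_{g}^{n}\overline{u}_{1}=0,
\]
where $\kappa\in\CC^{\times}$ is the residue of $\chi(g)$. So $\overline{u}_{1}$
is $\langle g\rangle$-torsion for every $1\ne g\in\Delta$. This contradicts
Corollary \ref{cor:at 1}.
\end{proof}

\begin{cor}\label{cor:map}
There exist a quotient domain $A$ of $\CC[\Gamma]$, of Krull dimension $d$ and
with $\CC[H]\to A$ injective, and a non-zero homomorphism $M\to K\otimes A$.
\end{cor}

\begin{proof}
Propositions \ref{prop:existence} and \ref{prop:rational solution} give a
non-zero homomorphism from $M$ to
$\mathcal{U}\otimes k=\bigoplus_{j}Kz^{j}\otimes k$. One of its components is a
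non-zero homomorphism $M\to K\otimes k$, where $\Gamma$ now acts on $k$ through
$\chi\iota^{j}$. Let $A\subset k$ be the image of $\CC[\Gamma]$ under this
character. It has the stated properties. Project $k$ onto a suitable copy of the
field of fractions of $A$, and clear the denominators in the images of finitely
many generators of $M$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{lem}\label{lem:critical}
Let $A$ be a quotient domain of $\CC[\Gamma]$ of any Krull dimension $d$. Let
$C=K\otimes A$ and $0\ne y\in C$. Then $\dim C/K[\Gamma]y<d$. Moreover, if $H$
has rank $d$ and $\CC[H]\to A$ is injective, then $y$ is not $H$-torsion.
\end{lem}

\begin{proof}
Let $H$ have rank $d$. If $\CC[H]\to A$ is not injective, then $C$ is
$H$-torsion. Otherwise $A$ has finite rank $n\ge1$ over $\CC[H]$. Choose
$\gamma_{1}=1,\gamma_{2},\dots,\gamma_{n}\in\Gamma$ such that the images of the
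$\sigma_{\gamma_{i}}$ in $A$ are independent over $\CC[H]$. They span $C_{H}$,
so $\rk_{H}C\le n$.

Multiply $y$ by a power of $x-1$ so that it is regular at $z=0$, with a non-zero
value in $A$. Since $A$ is a domain, the values at $z=0$ of the elements
$\sigma_{h\gamma_{i}}y$ ($h\in H$, $1\le i\le n$) are linearly independent over
$\CC$. These elements are therefore linearly independent over $K$. Hence $y$ is
not $H$-torsion, and $\rk_{H}K[\Gamma]y\ge n$, so that $C/K[\Gamma]y$ is
$H$-torsion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertion passes to directed unions. In view of (\ref{eq:free}), it is
enough to show that every finitely generated module $M$ of dimension $d\le r-2$
is constant. We use induction on $d$, the case $d=-1$ being trivial.

We first show that a non-zero finitely generated module of dimension at most $d$
has a non-zero constant submodule. By the induction hypothesis we may assume
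that all its non-zero submodules have dimension $d$. Among them choose one, $N$,
for which $\sum_{H}\rk_{H}N$ is least. Here $H$ runs over the coordinate
subgroups of rank $d$, and the sum is finite by Lemma \ref{lem:finite rank}.
Every non-zero submodule of $N$ then has the same ranks as $N$. By Lemma
\ref{lem:coordinates} we have $N_{H}\ne0$ for one of these $H$.

Corollary \ref{cor:map} gives a non-zero homomorphism $N\to C=K\otimes A$. By
Lemma \ref{lem:critical} its image has positive $H$-rank. Its kernel thus has
smaller $H$-rank than $N$, and must be zero. So $N\subset C$. By the same lemma
$\dim C/N<d$, and $C/N$ is constant by the induction hypothesis. The module $C$
is constant too, as $d<r$. By Lemma \ref{lem:constant}(i), $N$ is constant.

Now $M$ is noetherian, so it has a maximal constant submodule $M_{1}$. If
$M_{1}\ne M$, then $M/M_{1}$ has a non-zero constant submodule. Its preimage in
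$M$ is constant by Lemma \ref{lem:constant}(ii), which contradicts the
maximality of $M_{1}$.
\end{proof}

\section{The problem of Loxton and van der Poorten for mixed bases}\label{sec:series}

\subsection{The two theorems on series}

A series is $H$-Mahler if and only if its class in $\mathcal{P}/K$ is
$H$-torsion. Both theorems follow from the next statement.

\begin{prop}\label{prop:pure}
The $K[\Gamma]$-module $\mathcal{P}/K$ has no non-zero overdetermined submodule.
\end{prop}

\begin{proof}
Let $K\subset M\subset\mathcal{P}$ with $M/K$ overdetermined. Since $\dim K=0$,
the module $M$ is overdetermined, and $M=K\otimes W$ as in Theorem
\ref{thm:main}. Suppose that $w\in W$ does not lie in $\CC$, and let $\alpha$ be
the least non-zero exponent that occurs in it. The least non-zero exponents
$\gamma\alpha$ of the series $\sigma_{\gamma}w$ are distinct. So these series
are linearly independent over $\CC$, contrary to the definition of $W$. Hence
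$W=\CC$ and $M=K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Choose $\Gamma$ of rank at least $2$ containing the supports of $P$ and $Q$. By
Lemma \ref{lem:edges}, the class of $f$ generates an overdetermined submodule of
$\mathcal{P}/K$. By Proposition \ref{prop:pure} this class is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intersection}]
We start with a special case. Let $H$ be finitely generated, let $p$ and $q$ be
multiplicatively independent modulo $H$, and let $f$ be both
$\langle H,p\rangle$-Mahler and $\langle H,q\rangle$-Mahler. Put
$\Gamma=H\times\langle p,q\rangle$, and let $M\subset\mathcal{P}/K$ be generated
by the class of $f$. By Lemma \ref{lem:finite rank}, $\rk_{H}M<\infty$. The
submodule $M'$ given by Proposition \ref{prop:tidy} vanishes by Proposition
\ref{prop:pure}. Hence $f$ is $H$-Mahler.

In general we may assume that $H_{1}$ and $H_{2}$ are finitely generated. Put
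$H_{0}=H_{1}\cap H_{2}$, and suppose that $f$ is not $H_{0}$-Mahler. Consider
the pairs of groups $H_{0}\subset H'_{i}\subset H_{i}$ for which $f$ is not
$H'_{1}H'_{2}$-Mahler, and choose one for which the sum of the two ranks is
largest. Put $H=H'_{1}H'_{2}$. Each $H'_{i}$ has infinite index in $H_{i}$, for
otherwise $f$ would be $H'_{i}$-Mahler. Choose $p\in H_{1}$ of infinite order
modulo $H'_{1}$, and $q\in H_{2}$ of infinite order modulo $H'_{2}$.

If $p^{a}q^{b}=h_{1}h_{2}$ with $h_{i}\in H'_{i}$, then
$p^{a}h_{1}^{-1}=q^{-b}h_{2}$ lies in $H_{0}$, and so $a=b=0$. Thus $p$ and $q$
are independent modulo $H$. By maximality, $f$ is $\langle H,p\rangle$-Mahler
and $\langle H,q\rangle$-Mahler. The special case now gives a contradiction.
\end{proof}

\begin{cor}\label{cor:bases}
Let $f\in\mathcal{P}$ be $\Qp$-Mahler. There is a unique finite dimensional
subspace $B(f)\subset\Qp\otimes\QQ$ such that, for every $H$, the series $f$ is
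$H$-Mahler if and only if $B(f)\subset H\otimes\QQ$.
\end{cor}

\begin{proof}
Let $H_{0}$ be a finitely generated group of least rank for which $f$ is
$H_{0}$-Mahler. By Theorem \ref{thm:intersection}, $f$ is $H$-Mahler if and only
if $H\cap H_{0}$ has finite index in $H_{0}$. Take $B(f)=H_{0}\otimes\QQ$.
\end{proof}

\subsection{Recurrences and self-similar sets}

By a \emph{divide-and-conquer recurrence} with ratios $m_{1},\dots,m_{k}$ we
mean a relation
\[
u(n)=t(n)+\sum_{i=1}^{k}c_{i}\,u\Big(\Big\lfloor\frac{n+e_{i}}{m_{i}}\Big\rfloor\Big)
\qquad(n\gg0),
\]
where $m_{i}\ge2$ and $e_{i}$ are integers, $c_{i}\in\CC$, and $t$ is a
quasi-polynomial. We call a set $X\subset\NN$ \emph{self-similar} with ratios
$m_{1},\dots,m_{k}$ if, apart from finitely many integers, it is the disjoint
union of sets $m_{i}X+e_{i}$. Two lists of ratios are \emph{independent} if the
subgroups of $\Qp$ that they generate meet trivially.

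\begin{cor}
(i) A sequence that satisfies two divide-and-conquer recurrences with
independent lists of ratios is eventually a quasi-polynomial.

(ii) A set that is self-similar for two independent lists of ratios is
eventually periodic.
\end{cor}

\begin{proof}
Let $f$ be the generating series of the sequence or of the set. In both cases
\[
f(x)=\sum_{i}a_{i}(x)f(x^{m_{i}})+b(x),
\]
where $a_{i}=c_{i}x^{-e_{i}}(1+x+\cdots+x^{m_{i}-1})$ in (i) and
$a_{i}=x^{e_{i}}$ in (ii), and $b$ is a rational function whose poles in
$\CC^{\times}$ are roots of unity. The second list of ratios gives a second
equation, so $f$ is rational by Theorem \ref{thm:rational}. If
$\xi\in\CC^{\times}$ is a pole of $f$ and not a root of unity, the same is true
of some $\xi^{m_{i}}$. Repeating this would produce infinitely many poles. Hence
the coefficients of $f$ are eventually a quasi-polynomial. In (ii) they are also
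bounded, and so eventually periodic.
\end{proof}

\begin{example}
We can determine all the Mahler equations satisfied by the generating series $f$
of the sequence (\ref{eq:EHOPR}). The series $g=(1-x)f-1$ satisfies $Rg=2x$,
where
\[
R=1-\sigma_{2}-\sigma_{3}-\sigma_{6}.
\]
The exponents occurring in $g$ are exactly the numbers $2^{a}3^{b}$ with
$a,b\ge0$, so $g\notin K$. Let $\Gamma$ be generated by a finite set of primes
containing $2$ and $3$. Then $R$ is irreducible in $\CC[\Gamma]$, and the module
generated by $g$ in $\mathcal{P}/K$ is a non-zero quotient of
\[
K[\Gamma]/K[\Gamma]R=K\otimes\CC[\Gamma]/(R).
\]
By Lemma \ref{lem:critical} every proper quotient of this module is
overdetermined, which Proposition \ref{prop:pure} excludes. Hence $Pg\in K$ if
and only if $P$ is a left multiple of $R$. In particular $B(f)$ is spanned by
$2$ and $3$, and by \cite{Bec} the sequence is not $p$-regular for any $p$.
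\end{example}

Some hypothesis on the polytopes is needed in Theorem \ref{thm:rational},
because $P$ and $Q$ could be left multiples of the same operator. In that case
the polytope of this operator is a Minkowski summand of both $\mathcal{N}(P)$
and $\mathcal{N}(Q)$. We leave the following refinement open.

\begin{problem}
Does Theorem \ref{thm:rational} remain true if one only assumes that
$\mathcal{N}(P)$ and $\mathcal{N}(Q)$ have no common Minkowski summand of
positive dimension?
\end{problem}

\end{document}
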